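\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\Nef}{\mathsf N}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\mathbf L}
\newcommand{\by}{\mathbf y}
\newcommand{\power}[1]{[\![#1]\!]}

\begin{document}

\title{Birational invariance of the relative Fukaya category}
\author{Claude}
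\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that birational Calabi--Yau manifolds have the same relative Fukaya category. Relative to the complement of a common affine open set, the categories of the different models all arise by extension of scalars from one category, defined over a ring of power series attached to the movable cone. We also prove that in a conifold transition, or any transition through terminal singularities, the category of the smoothing contains a specialization of the category of the resolution. Both results hold in every dimension and with integer coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that birational Calabi--Yau manifolds are different large-volume limits of a single A-model, and that a conifold transition restricts this A-model to a locus on the boundary of the K\"ahler cone \cite{Mor1,Mor2}. The main results of this paper establish both predictions for the relative Fukaya category of Perutz and Sheridan \cite{PS}. They are stated in Sections \ref{ss:bir} and \ref{ss:smooth}.

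\subsection{Birational models}\label{ss:bir}

By a \emph{Calabi--Yau variety} we mean a normal complex projective variety of dimension $n\ge2$, with terminal singularities, whose canonical divisor is Cartier and torsion. Birational Calabi--Yau varieties are isomorphic in codimension one. Indeed, on a common resolution, the exceptional divisors over either variety are the components of the zero locus of the pluricanonical form.

\begin{defn}
A \emph{model} of a smooth affine variety $M$ is a Calabi--Yau variety $X\supset M$ such that $D=X\setminus M$ is the support of an effective ample Cartier divisor.
\end{defn}

Any finitely many smooth birational Calabi--Yau varieties are models of a common $M$. To see this, choose an effective ample divisor on each, and let $D$ be the union of their strict transforms. On each variety $D$ is the support of an ample divisor, so its complement is affine. These complements agree in codimension one, so they have the same ring of functions.

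The set $P$ of components of $D$ does not depend on the model. Neither does the following notion.

\begin{defn}
A \emph{movable cone} is a full-dimensional cone $\Nef\subset\R^P$, generated by finitely many effective divisors whose linear systems have no fixed components. We set
\[
\NE(\Nef)=\{\beta\in\Z^P:\ \delta\cdot\beta\ge0\text{ for all }\delta\in\Nef\},\qquad R(\Nef)=\Z\power{\NE(\Nef)}.
\]
If $X$ is a smooth model, we call $\Nef$ an \emph{$X$-cone} if its generators can be taken basepoint-free on $X$, and its interior contains an ample class.
\end{defn}

For an $X$-cone $\Nef$, the relative Fukaya category $\F(X,D,\Nef)$ of \cite{PS} is a curved deformation, over $R(\Nef)$, of the exact Fukaya category $\F(W)$ of a Liouville domain $W\subset M$. If $D$ does not have simple normal crossings, the notation means the symplectic relative Fukaya category of \cite[\S1.1]{PS}, for data chosen by the recipe of \cite[\S9]{PS}; we recall it in Section \ref{ss:forms}.

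If $X_1$ and $X_2$ differ by a flop, their coefficient rings are completed in opposite directions along the flopped curve, and neither contains the other. Our first result says that both categories descend to the intersection of the two rings, where they agree. The notion of gauge equivalence is defined in Section \ref{sec:alg}; it implies curved filtered quasi-equivalence in the sense of \cite{PS}.

\begin{thm}\label{thm:A}
Let $X_1,\dots,X_r$ be smooth models of $M$, let $\Nef_i$ be an $X_i$-cone, and let $\Nef$ be a movable cone containing every $\Nef_i$. There are K\"ahler forms on the $X_i$ with a common Liouville subdomain $W$, which is a deformation retract of $M$, and a deformation $\F$ of $\F(W)$ over $R(\Nef)$, with gauge equivalences
\[
\F\otimes_{R(\Nef)}R(\Nef_i)\;\cong\;\F(X_i,D_i,\Nef_i),\qquad i=1,\dots,r.
\]
\end{thm}

Every $\kappa$ in the interior of $\Nef$ gives a homomorphism $T^\beta\mapsto T^{\kappa\cdot\beta}$ from $R(\Nef)$ to the Novikov ring. Thus $\F$ continues the relative Fukaya category across the walls of the K\"ahler cone, and it is defined on the walls themselves.

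\subsection{Smoothings}\label{ss:smooth}

Let $X_0\subset\PP^N$ be a model of $M$, possibly singular, and let $A_0$ be a hyperplane section with support $X_0\setminus M$. A \emph{smoothing} of $(X_0,A_0)$ is a flat family $X_t\subset\PP^N$ over a disc, with a family of hyperplane sections $A_t$, such that $X_t$ and $A_t$ are smooth for $t\neq0$ and a power of the relative dualizing sheaf is trivial. The category $\F(X_t,A_t)$ is then defined over $\Z\power{T}$.

\begin{thm}\label{thm:B}
In the setting of Theorem \ref{thm:A}, with $r=0$ allowed, suppose that $A_0$ lies in the interior of $\Nef$ and that $(X_t,A_t)$ is a smoothing. Then $W$ and $\F$ can be chosen with the following further property. For small $t>0$ there is an exact symplectic embedding $W\to X_t\setminus A_t$. For any countable set of branes in $W$, the full subcategory of $\F(X_t,A_t)$ on their images is gauge equivalent to the corresponding subcategory of
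\[
\F\otimes_{R(\Nef)}\Z\power{T},\qquad T^\beta\mapsto T^{A_0\cdot\beta}.
\]
\end{thm}

\subsection{Applications}

Together, the two theorems relate the two sides of a transition. The case of a nodal threefold $X_0$ is the conifold transition.

\begin{cor}\label{cor:trans}
Let $X\to X_0$ be a small projective resolution of a Calabi--Yau variety, and let $X_t$ be a projective smoothing of $X_0$ whose relative dualizing sheaf is torsion. There are divisors $D\subset X$ and $A_t\subset X_t$ such that:
\begin{enumerate}
\item the relative Fukaya category of $(X,D)$ is gauge equivalent to one whose structure constants involve only finitely many monomials $T^\beta$ of each degree $A_0\cdot\beta$;
\item on any countable set of objects, its specialization along $T^\beta\mapsto T^{A_0\cdot\beta}$ is gauge equivalent to a full subcategory of $\F(X_t,A_t)$.
\end{enumerate}
\end{cor}

The substitution in (2) sets the Novikov variables of the contracted curves equal to $1$. For conifold transitions this is the point at which the quantum product of $X$ has a pole. It is also the specialization that defines the conjectural mirrors of smoothings in \cite{BK}. The proof is in Section \ref{ss:cor}.

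\begin{cor}\label{cor:rank}
Let $(L_0,b_0)$ and $(L_1,b_1)$ be branes with bounding cochains for $\F$, with coefficients in a field. Let $\kappa_i$ be a point of the interior of $\Nef_i$ with $\Q$-linearly independent coordinates. Then the rank of the Floer cohomology of the corresponding objects in $(X_i,\kappa_i)$, over the Novikov field, is independent of $i$. The rank in a smoothing $X_t$ is at least as large.
\end{cor}

\begin{proof}
All these Floer complexes are base changes of one finite free complex over the coefficient ring of $\F$. The map from that ring to the Novikov field given by $\kappa_i$ is injective, so it computes the generic rank. The rank can only increase under other specializations.
\end{proof}

\begin{rmk}
As with any statement about relative Fukaya categories, the objects are the Lagrangians that are exact in $W$. We do not compare with the Fukaya category of the closed manifold \cite{AFOOO}; that comparison is conjectured in \cite[\S1.4]{PS}. Nor do we treat divisorial contractions. The proof uses in an essential way that all discrepancies are positive.
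\end{rmk}

\subsection{Why the exceptional locus plays no role}

Let $Y$ be a common resolution of the models. Its canonical divisor $E$ is effective, and $U=Y\setminus E$ is an open subset of every model. We count discs in $U$, using almost complex structures that agree with the integrable one to infinite order along $E$.

Although $U$ is noncompact and $Y$ contains spheres of negative Chern number, the moduli spaces of dimension at most one are compact up to breaking. The reason is that the index of a disc is determined by its boundary and its intersection number with $E$. A limiting disc that touches $E$ therefore loses at least two dimensions, whatever spheres are attached to it. A limiting disc that avoids $E$ can only be attached to spheres through points of $U$, and these sweep out a set of real codimension four. The argument needs no control over spheres inside $E$, so it also applies to curves in a degenerating family $X_t$.

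\subsection{Relation to other work}

For quantum cohomology, Li and Ruan \cite{LR} treated flops and conifold transitions of threefolds, and Lee, Lin and Wang \cite{LLW} treated simple flops in higher dimensions. McLean \cite{McL} proved that birational Calabi--Yau manifolds have the same small quantum products, in the sense that both arise from one algebra over a common subring of the Novikov rings. Theorem \ref{thm:A} is the analogue of his theorem for Fukaya categories. We take from his work the idea of matching the K\"ahler forms on a large compact part of a common affine open set.

On the open-string side, \cite{BCR} compares disc invariants under toric crepant resolutions, and \cite{VWX} studies Fukaya categories of point blow-ups. For the toric models covered by homological mirror symmetry \cite{GHHPS}, the categories can be compared through their mirrors. We know of no earlier general comparison of Fukaya categories under birational maps or transitions of Calabi--Yau manifolds.

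Relative Fukaya categories were introduced by Seidel \cite{Sei02}, and coefficient rings attached to cones of divisors by Sheridan \cite{She}. Stabilizing divisors come from Cieliebak and Mohnke \cite{CM}, and the codimension-four argument for spheres from Hofer and Salamon \cite{HS}. We use the constructions of \cite{PS} that concern only the domains without change, and redo those that concern the target. Passing to a limit over energy cut-offs, as we do in Section \ref{sec:smooth}, is a method of \cite{FOOO}.

\subsection{Outline}

Section \ref{sec:alg} contains the algebra used to compare deformations. Section \ref{sec:target} introduces a class of targets with effective canonical divisor. Section \ref{sec:discs} proves transversality and compactness for discs in them. Section \ref{sec:cat} defines the category and proves its independence of choices. Section \ref{sec:bir} proves Theorem \ref{thm:A}, and Section \ref{sec:smooth} proves Theorem \ref{thm:B}.

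\section{Deformations of $A_\infty$ categories}\label{sec:alg}

Let $\A$ be a c-unital $\Z/2$-graded $A_\infty$ category over $\Z$, whose morphism spaces are free of finite rank. Let $R$ be one of the completed monoid rings above, and $\fm$ the ideal of series without constant term.

\begin{defn}
A \emph{deformation} of $\A$ is a curved $R$-linear $A_\infty$ structure on $\A\otimes R$ that reduces to $\A$ modulo $\fm$. A \emph{gauge equivalence} is a curved $A_\infty$ functor between deformations that reduces to the identity functor modulo $\fm$.
\end{defn}

Gauge equivalences are invertible. After choosing bases of the morphism spaces, deformations and gauge equivalences are described by integer \emph{coefficients}, indexed by a tuple of basis vectors and a monomial. A sequence \emph{converges} if each coefficient is eventually constant.

Let $\A^{(2)}$ be the category with two objects $L^0,L^1$ for each object $L$ of $\A$, and structure maps that ignore the labels. A deformation $\C$ of $\A^{(2)}$ restricts to two deformations $\C|_0$ and $\C|_1$ of $\A$. Conversely, a deformation $\B$ of $\A$ pulls back to a deformation $\B^{(2)}$ of $\A^{(2)}$.

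\begin{lem}\label{lem:double}
One can assign to each deformation $\C$ of $\A^{(2)}$ a gauge equivalence $g(\C):\C|_0\to\C|_1$, so that each coefficient of $g(\C)$ depends on finitely many coefficients of $\C$, and $g(\B^{(2)})=\mathrm{id}$.
\end{lem}

\begin{proof}
Let $K^*$ be the complex of Hochschild cochains of $\A^{(2)}$ that vanish when all labels are $1$. It is the dual of a complex $K_*$ of free abelian groups. The inclusion of the objects labelled $1$ is a quasi-equivalence, so over any field it induces an isomorphism on Hochschild cohomology \cite[\S2]{Sei08}. Hence $K_*$ is acyclic over every prime field. It is therefore acyclic over $\Z$, and so contractible. The dual of a contraction is a contraction $\eta$ of $K^*$, for which each coefficient of $\eta(c)$ depends on finitely many coefficients of $c$.

Put $\B=\C|_1$, and suppose that $\C\equiv\B^{(2)}$ modulo $\fm^j$. This holds for $j=1$. The difference of the two structures modulo $\fm^{j+1}$ is a cocycle $c\in K^*\otimes\fm^j/\fm^{j+1}$. The formal diffeomorphism $\mathrm{id}\pm\eta(c)$ removes it, and does not change $\C|_1$. Iterating gives a gauge equivalence $\C\to\B^{(2)}$. Let $g(\C)$ be its restriction to the objects labelled $0$. Both assertions follow from the construction.
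\end{proof}

\begin{lem}\label{lem:limit}
Let $\C_0,\C_1,\dots$ be deformations of $\A^{(2)}$ with $\C_\nu|_1=\C_{\nu+1}|_0$. If $\C_\nu$ converges to $\B^{(2)}$, then $\C_0|_0$ is gauge equivalent to $\B$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:double}, $g(\C_\nu)$ converges to the identity. A given coefficient of a composite $g\circ G$ involves only finitely many coefficients of $g$, belonging to a set that does not depend on $G$. So the composites $g(\C_\nu)\circ\dots\circ g(\C_0)$ converge. Each $A_\infty$ functor equation involves finitely many coefficients, so the limit is a gauge equivalence $\C_0|_0\to\B$.
\end{proof}

\section{Target geometry}\label{sec:target}

\subsection{Targets}

\begin{defn}
A \emph{target} consists of:
\begin{itemize}
\item a projective manifold $(Y,J_0)$ of dimension $n$, with a K\"ahler form $\omega$;
\item a Liouville subdomain $(W,\theta)$, with a collar and an almost complex structure $J^c$ on the collar that makes it convex in the sense of \cite[\S3.1]{PS};
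\item finitely many smooth divisors $E_j$ and $V_q$ $(q\in Q)$, which meet transversely and are disjoint from $W$ and the collar;
\item a finite list of closed $(1,1)$-forms on $Y$, including $\omega$.
\end{itemize}
We write $U=Y\setminus\bigcup E_j$, and require:
\begin{enumerate}
\item[] \textbf{(Canonical)} Some power $K_Y^m$ has a section $\Omega$ with divisor $mE$, where $E=\sum a_jE_j$ and the $a_j$ are positive integers.
\item[] \textbf{(Copies)} Each class $[V_q]\in H^2(Y,W)$ is shared by at least $n+1$ of the divisors.
\item[] \textbf{(Energy)} The class $[\omega;\theta]\in H^2(Y,W;\R)$ lies in the span of the $[V_q]$ and $[E_j]$.
\item[] \textbf{(Forms)} The listed forms are positive on $U$, and agree with $\omega$ on $W$ and the collar.
\end{enumerate}
A \emph{marking} is a subset $I\subset Q$ such that $[\omega';\theta]=\sum_{q\in I}c_q[V_q]$ with $c_q\ge0$, for one of the listed forms $\omega'$. We write $V^I=\bigcup_{q\in I}V_q$.
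\end{defn}

We will have $J^c=J_0$ except in Section \ref{sec:smooth}.

\subsection{Almost complex structures}

Consider the Fr\'echet space of $J_0$-antilinear endomorphisms $\sigma$ of $TY$ that preserve each $TV_q$, vanish to infinite order along $E$, and are bounded on $U$ in the metric of each listed form. Let $\J$ be the open convex subset on which all these sup norms are less than $1$. We identify $\sigma\in\J$ with
\[
J=J_0(1+\sigma)(1-\sigma)^{-1}.
\]
This is S\'evennec's parametrization. For a listed form $\omega'$ and $v=(1-\sigma)w$ we have $\omega'(v,Jv)=|w|^2-|\sigma w|^2$. So $J$ tames $\omega$ on $Y$, and tames every listed form on $U$. All the $V_q$ and $E_j$ are $J$-complex. When $E=\emptyset$ and $\omega$ is the only listed form, $\J$ contains the almost complex structures used in \cite{PS}.

We fix a set of branes in $W$, with regular Floer data and perturbation data for discs without interior marked points. These define the exact Fukaya category $\A$, and we call them the \emph{exact data}. Their Hamiltonians are supported in $W$, and their almost complex structures equal $J^c$ on the collar. Beyond the collar we allow any consistent extension in $\J$.

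\begin{lem}\label{lem:pos}
Let $J\in\J$, and let $I$ be a marking.
\begin{enumerate}
\item Every $J$-holomorphic sphere $C$ has $V_q\cdot C\ge0$ for all $q$. If $C$ is nonconstant and meets $U$, then $c_1(Y)\cdot C\le0$, and $V_q\cdot C>0$ for some $q\in I$.
\item A $J$-holomorphic disc with boundary on a brane is constant if it is disjoint from $V^I$.
\item A solution of the equation given by the exact data lies in $W$ if it is disjoint from $V^I$.
\end{enumerate}
\end{lem}

\begin{proof}
The $n+1$ copies of $V_q$ have empty intersection, so $C$ is not contained in all of them. Positivity of intersection gives $V_q\cdot C\ge0$. If $C$ meets $U$, it also gives $c_1(Y)\cdot C=-E\cdot C\le0$. If $C$ is moreover nonconstant, then $\sum c_qV_q\cdot C=\int_C\omega'>0$. This proves (1).

In (2) and (3) we have $[\omega';\theta](u)=0$. In (2) this number is the $\omega'$-area of $u$, since the brane is exact. In (3), cut $u$ along a regular level of the collar, as in \cite[\S3.1]{PS}. Convexity and Stokes' theorem show that the outer part has nonpositive $\omega'$-area. Each of its components meets $U$, so would have to be constant. Hence the outer part is empty, and we let the level approach $\partial W$.
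\end{proof}

\subsection{Index}

Let $u$ be a disc in $Y$ with boundary on branes and asymptotic to Hamiltonian chords. The form $\Omega$ trivializes $K_Y^m$ over $W$. Measuring the boundary conditions against this trivialization, the Fredholm index of $u$ is
\begin{equation}\label{eq:index}
i(u)=i_\partial(u)-2E\cdot u .
\end{equation}
Here $i_\partial(u)$ depends only on the homotopy class of the boundary data, and it is additive under breaking along chords. If $u$ has $k$ inputs, we put $\delta(u)=i(u)+k-2$.

\section{Holomorphic discs}\label{sec:discs}

Fix a target and a marking $I$.

\subsection{Perturbation data}\label{ss:data}

Let $\mathcal R_{k,\ell}$ be the moduli space of discs with $k+1$ boundary punctures and $\ell$ interior marked points. We use the strip-like ends and thick-thin decomposition of \cite[\S5.2]{PS}. In particular, the thin regions avoid the marked points. The group $\Sym(\ell)$ acts freely on $\mathcal R_{k,\ell}$ \cite[\S5.1]{PS}.

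A \emph{universal choice of perturbation data} $\bP$ is defined as in \cite[\S5.4]{PS}, with values in our set $\J$. For each $k+2\ell\ge2$ and each tuple $\bL$ of branes, it gives structures $J_z\in\J$ and a one-form $K$ with values in Hamiltonians supported in $W$, on the compactified universal curve. The data are $\Sym(\ell)$-equivariant, agree with the Floer data on thin regions, and satisfy the usual boundary condition. For $\ell=0$ they are the exact data. On nodal curves they satisfy:
\begin{enumerate}
\item[] \textbf{(Constant on spheres)} On a tree of spheres, $K=0$ and $J$ is equal to its value at the attaching point.
\item[] \textbf{(Consistent on discs)} On a disc component, the datum is the one chosen for that component, with its interior nodes treated as marked points.
\end{enumerate}
Such data are constructed in \cite[\S5.4]{PS} by induction on $k+2\ell$. That construction uses nothing about the target except that the data take values in a convex set.

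For a tuple $\by$ of chords and a vector $\beta=(\beta_q)_{q\in Q}$, let $\M(\by,\beta)$ be the space of pairs $(r,u)$ as follows. The point $r$ lies in $\mathcal R_{k,\ell}$, where $\ell=\sum_{q\in I}\beta_q$. The map $u$ takes values in $U$, solves the perturbed Cauchy--Riemann equation with asymptotics $\by$, and has $V_q\cdot u=\beta_q$. For each $q\in I$, a fixed set of $\beta_q$ marked points maps to $V_q$. By positivity, the marked points are then all the intersections with $V^I$, and these are transverse.

For $\ell=0$, Lemma \ref{lem:pos} shows that we obtain the moduli spaces defining $\A$; we include the Floer strips modulo translation among them. The virtual dimension of $\M(\by,\beta)$ at $u$ is $\delta(u)$.

\subsection{Admissible data}

The next definition describes the discs that can occur in a Gromov limit.

\begin{defn}
A \emph{solution} is a pair $(r,u)$, with $r\in\mathcal R_{k,\ell}$ and $\ell\ge1$, where $u$ is a map to $Y$ solving the equation given by $\bP$. We require that every point of $u^{-1}(V^I)$ is marked, and that each marked point $z$ satisfies at least one of the following:
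\begin{enumerate}
\item[(a)] $u(z)\in V^I$;
\item[(b)] $u(z)\in E$;
\item[(c)] $u(z)\in U$, and $u(z)$ lies on a nonconstant $J_z$-holomorphic sphere.
\end{enumerate}
The solution is \emph{defective} if (c) holds at some marked point. It is also defective if, at some point $z$ with $u(z)\in U$, the local intersection numbers $\iota_q(u,z)$ with the divisors $V_q$, $q\in Q$, have sum at least $2$.
\end{defn}

\begin{defn}
We call $\bP$ \emph{admissible} if:
\begin{enumerate}
\item[] \textbf{(Regular)} The spaces $\M(\by,\beta)$ are regular wherever $\delta\le1$.
\item[] \textbf{(Bounds)} Every solution has $\delta\ge0$, and every defective solution has $\delta\ge2$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:PS}
Suppose that $E=\emptyset$, $I=Q$, and $\{V_q\}$ is a system of divisors in the sense of \cite{PS}. Then data that are regular in the sense of \cite[\S5.6]{PS} are admissible.
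\end{lem}

\begin{proof}
\textbf{(Regular)} is part of their definition. They show in \cite[\S5.6]{PS} that, in a total class of virtual dimension at most $1$, there is no disc with a bubble tree attached or with a non-canonical tangency condition. Since $c_1(Y)$ is torsion, attaching spheres does not change the index. So there is no defective solution with $\delta\le1$. A solution that is not defective lies in some $\M(\by,\beta)$, and so has $\delta\ge0$.
\end{proof}

\subsection{Transversality}

\begin{prop}\label{prop:trans}
Suppose that admissible data have been chosen for all the moduli spaces in the boundary of $\overline{\mathcal R}_{k,\ell}$, where $\ell\ge1$. Then any consistent extension has arbitrarily small perturbations that are consistent and admissible. In particular, admissible data exist.
\end{prop}

\begin{proof}
Choose a countable dense family of perturbations of $(J,K)$ that are equivariant, are compactly supported over the open stratum and off the thin regions, and whose $J$-parts are compactly supported in $U$. We perturb by series in these, with coefficients decaying quickly enough that the series form a Banach space of smooth perturbations. Since $\Sym(\ell)$ acts freely, equivariance imposes no condition near a given $r$.

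Consider a solution, together with a choice of one of (a), (b), (c) at each marked point. In case (c), choose a simple sphere through the point, not contained in $E$. If the sphere lies in two of the $V_q$, discard it and only record that $u(z)$ lies on both. Otherwise regard it as a sphere in $Y$, or in the unique $V_q$ that contains it. We may also impose, at one marked or unmarked point in $U$, that $u$ lies on two of the $V_q$ or is tangent to one. This defines countably many moduli problems.

We claim that their universal moduli spaces are regular. Each sphere has an injective point in $U$ that lies on no divisor $V_q$ except one containing the sphere. Varying $J$ near that point, for $z$ near the corresponding marked point, makes the linearized equation of the sphere surjective \cite[\S3.2]{MS}. This can be done independently at the different marked points.

Next vary $K$, which does not affect the spheres. Part of the boundary of the disc lies outside the thin regions and maps to the interior of $W$. On an open set nearby, variations of $K$ give arbitrary inhomogeneous terms \cite[\S9k]{Sei08}. By unique continuation, the linearized equation of the disc is then surjective, even with prescribed values at finitely many interior points and a prescribed normal derivative at one of them \cite[\S6]{CM}. This proves the claim. By the Sard--Smale theorem, all the moduli problems are regular for a generic perturbation. In particular \textbf{(Regular)} holds.

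It remains to count dimensions. Without constraints, the pairs $(r,u)$ form a space of dimension $\delta+2\ell$. A marked point of type (a) or (b) subtracts $2$. By Lemma \ref{lem:pos}, a sphere meeting $U$ has $c_1(Y)\cdot C\le0$. If it lies in $V_q$, it also has $c_1(V_q)\cdot C=c_1(Y)\cdot C-V_q\cdot C\le0$. In either case the sphere, with a point on it, contributes at most $2n-4$ dimensions, and the matching condition subtracts $2n$. So a point of type (c) subtracts at least $4$.

Likewise, a double intersection or a tangency subtracts $4$ at a marked point. At an unmarked point it subtracts $4$ and adds $2$ for the position of the point. Thus a solution lies in a manifold of dimension at most $\delta$, and a defective solution in one of dimension at most $\delta-2$. This gives \textbf{(Bounds)}.
\end{proof}

\subsection{Compactness}

\begin{prop}\label{prop:compact}
Let $\bP$ be admissible. Every sequence in $\M(\by,\beta)$ with fixed $\delta\le1$ has a subsequence converging to a broken disc in $U$, with no sphere components, whose components belong to the spaces $\M(\by',\beta')$. If $\delta=0$ there is no breaking.
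\end{prop}

\begin{proof}
By \textbf{(Energy)}, the energy is bounded. So a subsequence converges, with its marked points, to a stable map to $Y$. Let $u_\alpha$ be the disc and strip components of the limit, and $b$ the number of boundary nodes.

Let $z$ be an interior point of $u_\alpha$, and $\tau$ the tree of spheres attached there, possibly empty. For $q\in I$, let $m_q$ be the number of marked points on $V_q$ that converge to $z$ or into $\tau$. Computing intersection numbers on a small disc about $z$ gives
\begin{equation}\label{eq:local}
m_q=\iota_q(u_\alpha,z)+V_q\cdot\tau .
\end{equation}
Both terms on the right are nonnegative. Call $z$ \emph{special} if some $m_q>0$. Then every point of $u_\alpha^{-1}(V^I)$ is special.

Suppose that $u_\alpha(z)\in U$. If $\tau$ is nonconstant, it contains a nonconstant $J_z$-holomorphic sphere through $u_\alpha(z)$. By Lemma \ref{lem:pos} and \eqref{eq:local}, $z$ is special, and it satisfies (c). If $\tau$ is constant or empty and $z$ is special, then $z$ satisfies (a). If $\tau$ is constant and nonempty, it contains at least two marked points, so $\sum_q\iota_q(u_\alpha,z)\ge2$.

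A component without special points is disjoint from $V^I$. By Lemma \ref{lem:pos}, it cannot be a disc bubble at a boundary point, and it lies in $W$. So it belongs to a moduli space defining $\A$, and has $\delta\ge0$. Every other component, with its special points marked, is a solution, by \textbf{(Consistent on discs)}. By the previous paragraph, it is defective if it carries a tree of spheres at a point of $U$.

The curves in the sequence are disjoint from $E$, and their boundaries converge. So \eqref{eq:index} gives
\begin{equation}\label{eq:sum}
\sum_\alpha\delta(u_\alpha)=\delta-b-2\sum_\alpha E\cdot u_\alpha .
\end{equation}
The left side is nonnegative by \textbf{(Bounds)}. Each $E\cdot u_\alpha$ is a nonnegative integer, positive if $u_\alpha$ meets $E$. Since $\delta\le1$, no component meets $E$. Then the left side is at most $1$, so no component is defective. Hence there are no spheres, and $b\le\delta$.
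\end{proof}

\section{The category and its dependence on choices}\label{sec:cat}

Let $\bP$ be admissible. We define $\mu^k$ by counting the elements of $\M(\by,\beta)$ with $\delta=0$, modulo relabelling of the marked points, with weight $T^\beta$ and with the signs of \cite[\S6]{PS}. Relabelling acts freely and preserves signs. The counts are finite by Proposition \ref{prop:compact}.

By the same proposition, the one-dimensional moduli spaces are compactified by pairs of rigid discs in $U$. The usual gluing argument gives the $A_\infty$ equations, as in \cite[\S6]{PS}. We obtain a deformation $\F_{\bP}$ of $\A$, whose monomials satisfy $\beta_q\ge0$ for \emph{all} $q\in Q$.

\begin{prop}\label{prop:indep}
For a fixed target and marking, any two admissible choices $\bP^0,\bP^1$ give gauge equivalent deformations.
\end{prop}

\begin{proof}
Take two copies $L^0,L^1$ of each brane, and use exact data that do not depend on the labels over $W$ and the collar. Use $\bP^i$ when all labels are $i$, and extend to mixed labels by Proposition \ref{prop:trans}. These \emph{doubled data} define a deformation of $\A^{(2)}$ with restrictions $\F_{\bP^0}$ and $\F_{\bP^1}$. Now apply Lemma \ref{lem:double}.
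\end{proof}

\begin{prop}\label{prop:marking}
Let $\bP^0$ be admissible for a marking $I$, and $\bP^1$ for the marking $Q$, on the same target. Then $\F_{\bP^0}$ and $\F_{\bP^1}$ are gauge equivalent.
\end{prop}

\begin{proof}
We mark the intersections with all the $V_q$, and call a marked point \emph{forgettable} if $q\notin I$. An interior node is forgettable if all the marked points above it are.

We use the doubled data constructed in \cite[\S\S7.1--7.2]{PS}, again with values in $\J$. They equal $\bP^1$ when all labels are $1$. When all labels are $0$, they are pulled back from $\bP^0$ by forgetting the forgettable points. A component with all labels $0$ that is collapsed by this forgetting carries either the Floer data, or a constant $J$ with $K=0$. For mixed labels the data are any consistent extension, equivariant under the permutations that preserve forgettability. We take the exact data when $\ell=0$, and apply Proposition \ref{prop:trans} to the mixed labels when $\ell\ge1$.

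We check that the proof of Proposition \ref{prop:compact} applies. Only the components with all labels $0$ need attention.

Suppose first that such a component has no unforgettable special point. By \eqref{eq:local} it is disjoint from $V^I$, so it lies in $W$ by Lemma \ref{lem:pos}. A special point on it would carry a nonconstant tree meeting $U$. That tree would contain an unforgettable point, by Lemma \ref{lem:pos} and \eqref{eq:local}. So the component has no special points. In particular, no tree of discs with only forgettable points bubbles off the boundary.

Suppose next that the component has an unforgettable special point. Dropping its forgettable special points gives a solution for $\bP^0$. If a tree of spheres is attached at a point of $U$, this solution is defective. This is why defects were defined using all $q\in Q$ and all points of the domain. So \eqref{eq:sum} and \textbf{(Bounds)} apply as before.

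Finally, a disc for $\bP^0$ with $\delta\le1$ is not defective. So it meets the $V_q$ transversely and at distinct points. Marking the additional intersections therefore identifies the moduli spaces for $\bP^0$ with those labelled $0$, modulo relabelling. This identification preserves regularity, and it preserves signs because the intersections are positive. We get a deformation of $\A^{(2)}$ with the required restrictions, and Lemma \ref{lem:double} concludes the proof.
\end{proof}

\section{Birational models}\label{sec:bir}

In this section we prove Theorem \ref{thm:A}. If $(X_0,A_0)$ is not given, take $X_0=X_1$, and let $A_0$ be a very ample divisor in the interior of $\Nef_1$.

\subsection{The common resolution}

Consider the following finite list of linear systems: the hyperplane sections of $X_0$, basepoint-free generators of each $\Nef_i$, and generators of $\Nef$ without fixed components. Each has a distinguished member supported on the boundary of $M$.

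Choose a closed subset $Z\subset X_0\setminus M$ of codimension at least two, such that $U=X_0\setminus Z$ is smooth, embeds openly in each $X_i$, and contains no base point of these linear systems. By Hironaka's theorem, there is an ideal sheaf with zero set $Z$ whose blow-up $\pi_0:Y\to X_0$ has the following properties. The variety $Y$ is smooth, and $Y\setminus U$ is a simple normal crossings divisor $\bigcup E_j$. The rational maps $\pi_i:Y\to X_i$ are morphisms. The moving parts of our linear systems are basepoint-free on $Y$.

Every $E_j$ is exceptional over the terminal variety $X_0$, so \textbf{(Canonical)} holds. Also $Y\setminus M$ is the support of an effective ample divisor, namely a large multiple of $\pi_0^*A_0$ minus the divisor of the ideal. We put $Z_i=X_i\setminus U$, so that $\pi_i^{-1}(Z_i)=\bigcup E_j$.

\subsection{K\"ahler forms and divisors}\label{ss:forms}

For each $X\in\{X_0,\dots,X_r,Y\}$, choose an effective ample divisor supported on the whole of $X\setminus M$. For $X_0$ take $A_0$, and for $X_i$ take one in the interior of $\Nef_i$. Let $h_X=-\log\|s_X\|$, where $s_X$ is the defining section and the metric has positive curvature. For $X_0$ use the Fubini--Study metric, and write $h=h_{X_0}$. These functions are strictly plurisubharmonic exhaustions of $M$.

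On a resolution of $Y$ in which the boundary has normal crossings, each $h_X$ is locally $-\sum_kb_k\log|z_k|$ plus a smooth function, with all $b_k>0$. Differentiating along the radial vector field in the $z_k$ shows that, outside a compact subset of $M$, no convex combination of the $dh_X$ vanishes. Choose $c$ so that this compact set lies in $\{h<c\}$, and put
\[
W=\{h\le c\},\qquad W^+=\{h\le c+1\},\qquad\theta=-d^ch .
\]

For $X\ne X_0$, replace $h_X$ by a regularized maximum of $h$ and $\lambda h_X-C$. If first $\lambda$ and then $C$ are large, the new function equals $h$ near $W^+$, and equals $\lambda h_X-C$ near infinity. It is strictly plurisubharmonic and has no critical points outside the interior of $W$. It therefore defines a K\"ahler form $\omega_X$ on $X$, for which $W$ is a Liouville subdomain with a convex collar. For $X=X_i$ these are data of the kind used in \cite[\S9.1]{PS}. We take $\omega=\omega_Y$, and list $\omega$ together with the pullbacks of $\omega_{X_0},\dots,\omega_{X_r}$.

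From each of our linear systems choose $n+1$ general members, so close to the distinguished member $\delta$ that they are disjoint from $W^+$. Let the $V_q$ be their strict transforms in $Y$. By Bertini's theorem they are smooth and transverse to each other and to the $E_j$.

Each such member differs from $\delta$ by the divisor of a function close to $1$ on $W$. So for a disc $u$ in $U$ we have
\[
V_q\cdot u=\delta\cdot[u],\qquad\text{where }[u]=(D_p\cdot u)_{p\in P}\in\Z^P .
\]
The classes $\delta$ span $\R^P$, which gives \textbf{(Energy)}. Thus $Y$ is a target. The weight of a disc can be identified with $[u]$, and it lies in $\NE(\Nef)$.

Let $I_0\subset Q$ index the hyperplane sections of $X_0$, and let $I_i$ index the divisors coming from $\Nef_i$. These divisors are full preimages under $\pi_0$ and $\pi_i$ respectively. By the Poincar\'e--Lelong formula, $I_0,\dots,I_r$ are markings. For $i\ge1$, the divisors indexed by $I_i$ form a system of divisors in $X_i$, as in \cite[\S9.2]{PS}.

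We choose the exact data with $\sigma$ supported in $W$ and of norm less than $1/10$. They then satisfy the bound imposed in \cite{PS}, which holds whenever $\|\sigma\|<1/5$.

\begin{defn}\label{def:F}
We let $\F$ be the deformation of $\F(W)$ over $R(\Nef)$ given by admissible data on $Y$ for the marking $Q$.
\end{defn}

\subsection{Lifting curves}

\begin{lem}\label{lem:lift}
Let $X$ be either a smooth model $X_i$, or $X_0\subset\PP^N$. Let $u$ be a map from a connected Riemann surface to $X$ that meets $U$. Suppose that $u$ is pseudoholomorphic near $X\setminus U$ for a domain-dependent structure on $X_i$, respectively $\PP^N$. Suppose that this structure agrees with $J_0$ to infinite order along $X\setminus U$, and restricts on $U$ to a family in $\J$. Then $u$ lifts to a smooth pseudoholomorphic map to $Y$.
\end{lem}

\begin{proof}
Locally on $X$, the variety $Y$ is the closure of the graph of $[f_0:\dots:f_s]$, where the $f_j$ are holomorphic functions on the ambient manifold whose common zero set in $X$ is $X\setminus U$. For $X_0$ we take generators of the ideal that was blown up. For $X_i$ we use that its local rings are factorial.

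By the {\L}ojasiewicz inequality, $|J-J_0|\le C|f|$ on $X$. Hence $v=f\circ u$ satisfies $|\bar\partial v|\le C'|v|$ locally. By the similarity principle \cite[Theorem 2.3.5]{MS}, $v=\Phi w$, where $w$ is holomorphic and $\Phi$ is an invertible matrix function of class $W^{1,p}$, $p>2$. Since the domain is connected and $u$ meets $U$, the zeros of $v$ are isolated. Moreover $[v]$ extends across them as a $W^{1,p}$ map. So $u$ has a $W^{1,p}$ lift, which solves the Cauchy--Riemann equation almost everywhere. It is smooth by elliptic regularity.
\end{proof}

\begin{prop}\label{prop:descend}
Let $i\ge1$, and let $\bP$ be admissible on $Y$ for the marking $I_i$. Then $\bP$ descends to admissible data on the target $X_i$, with divisors indexed by $I_i$. The moduli spaces with $\delta\le1$ on $Y$ and $X_i$ are the same.
\end{prop}

\begin{proof}
The derivatives of $\pi_i^{-1}$ grow at most polynomially towards $Z_i$. So an endomorphism $\sigma$ that vanishes to infinite order along $E$ descends to one that vanishes to infinite order along $Z_i$. The resulting structure tames $\omega_{X_i}$ and preserves the divisors.

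Let $u$ be a solution in $X_i$, and $\tilde u$ its lift given by Lemma \ref{lem:lift}. A marked point of $u$ that maps to $Z_i$ has type (b) for $\tilde u$. At any other marked point the type is unchanged, since a sphere through a point of $U$ also lifts. So $\tilde u$ is a solution in $Y$. The form $\Omega$ has no zeros on $X_i$, so \eqref{eq:index} gives
\[
\delta(u)=\delta(\tilde u)+2E\cdot\tilde u .
\]
If $u$ meets $Z_i$, then $\delta(u)\ge2$. Otherwise $\delta(u)=\delta(\tilde u)$, and $\tilde u$ is defective if $u$ is. This proves \textbf{(Bounds)} for $X_i$. It also shows that all discs with $\delta\le1$ lie in $U$, which gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $i$, and choose admissible data $\bP$ on $Y$ for the marking $I_i$. By Proposition \ref{prop:marking}, $\F$ is gauge equivalent to $\F_\bP$ over $R(\Nef)$. By Proposition \ref{prop:descend}, $\F_\bP\otimes R(\Nef_i)$ is defined by admissible data on $X_i$. By Lemma \ref{lem:PS}, so is $\F(X_i,D_i,\Nef_i)$, when it is constructed from our exact data. Proposition \ref{prop:indep}, applied on $X_i$, shows that the two are gauge equivalent.
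\end{proof}

\section{Smoothings}\label{sec:smooth}

We keep the notation of Section \ref{sec:bir}, and fix a countable set of branes. The parameter $t$ ranges over a small real interval $[0,t_0]$.

\subsection{The smooth fibres}

Give $X_t$ the Fubini--Study form, and $X_t\setminus A_t$ the Liouville form $\theta_t$ defined by the norm of the section. The family is smooth along $U$. By Moser's argument there is a smooth family of embeddings $\phi_t:W^+\to X_t\setminus A_t$, starting with the inclusion, such that $\phi_t^*\theta_t-\theta$ is exact.

For $q\in I_0$, let $V_{q,t}\subset X_t$ be cut out by the same hyperplane as $V_q$. These hyperplanes are general, so for small $t>0$ the $V_{q,t}$ are smooth and transverse. They are disjoint from $\phi_t(W^+)$, and homologous to $A_t$ relative to it. Thus $X_t$ is a target, with $E=\emptyset$, domain $\phi_t(W)$, collar structure $J^c=\phi_{t*}J_0$, and coefficient ring $\Z\power T$.

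We transport the exact data by $\phi_t$ on $W$ and the collar, and interpolate to the complex structure of $X_t$ inside $\phi_t(W^+)$. For small $t_0$ the resulting endomorphisms have norm less than $1/5$. They define the same category $\A$.

\begin{lem}\label{lem:PSt}
For $t>0$, admissible data on the target $X_t$ define a deformation that is gauge equivalent to the full subcategory of $\F(X_t,A_t)$ on our branes.
\end{lem}

\begin{proof}
The category $\F(X_t,A_t)$ is defined using a Liouville domain $W_t$, which we may take to contain $\phi_t(W^+)$, and a system $V'$ of hyperplane sections close to $A_t$. Choose $V'$ transverse to the $V_{q,t}$, and use the transported exact data for our branes.

Adding $V'$ to our target gives a target with two markings, one given by the $V_{q,t}$ and one by $V'$. By Proposition \ref{prop:marking}, applied twice, they give gauge equivalent deformations. Admissible data for the first marking are admissible for the original target. Admissible data for the second are admissible for the target with domain $W_t$ and divisors $V'$. Now apply Proposition \ref{prop:indep} to each of these two targets, and Lemma \ref{lem:PS} to the second.
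\end{proof}

\subsection{Transporting the perturbation data}

Let $\sigma_1,\sigma_2,\dots$ be a dense sequence among the allowed endomorphisms on $Y$ that are compactly supported in $U$. Extend each $\sigma_j$ to a smooth family $\tilde\sigma_{j,t}$ of antilinear endomorphisms of $T\PP^N$, which vanish near $Z$ and preserve $TX_t$ and $TV_{q,t}$. This is possible by a partition of unity, since near a point of $U$ the family and its divisors are coordinate subspaces in suitable holomorphic coordinates.

Choose $\epsilon_j>0$ so small that $\sum\epsilon_j\sigma_j$ and $\sum\epsilon_j\tilde\sigma_{j,t}$ converge absolutely in all the relevant norms, and that the sums of their sup norms are less than $1/10$.

The inductive construction and Proposition \ref{prop:trans} use only convexity and a dense set of perturbations. So there are admissible data $\bP$ on $Y$, for the marking $I_0$, whose almost complex structures have the form
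\[
\sigma=\sigma_W+\sum_ja_j\epsilon_j\sigma_j .
\]
Here $\sigma_W$ is supported in $W$ and has norm less than $1/10$, and $(a_j)$ is a smooth function on the universal curve with values in the open unit ball of $\ell^1$. For the exact data, $a_j=0$. Put $\B=\F_\bP\otimes\Z\power T$. By Proposition \ref{prop:marking}, $\B$ is gauge equivalent to the specialization of $\F$ in Theorem \ref{thm:B}.

Transport $\sigma_W$ and $K$ to $X_t$ as we did the exact data, and replace $\sigma_j$ by $\tilde\sigma_{j,t}$. This gives a universal choice $\bP_t$ on $X_t$, with $\|\sigma\|<1/3$, which need not be admissible. Using tubular neighbourhoods near $W^+$, its almost complex structures extend to tame ones on $\PP^N$, which depend smoothly on $t\in[0,t_0]$. At $t=0$ they agree with the standard structure to infinite order along $Z$.

Let $t_\nu\to0$. We say that doubled data $\mathbf Q_\nu$ on $X_{t_\nu}$ \emph{converge to $\bP$} if the following holds for each $(k,\ell,\bL)$, whatever the labels. The Hamiltonian terms converge in $C^\infty$ to those of $\bP$, under $\phi_{t_\nu}$. The almost complex structures have extensions to $\PP^N$ that converge in $C^\infty$ to the extensions just constructed at $t=0$.

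\begin{prop}\label{prop:cont}
If admissible doubled data $\mathbf Q_\nu$ converge to $\bP$, then the deformations of $\A^{(2)}$ that they define converge to $\B^{(2)}$.
\end{prop}

\begin{proof}
Fix the chords and the degree, and let $u_\nu$ be discs for $\mathbf Q_\nu$ with $\delta=0$. Their energy is bounded. The estimates behind Gromov compactness are local in the target. Near $W$, which contains the branes and the Hamiltonian terms, they can be made in the smoothly varying manifolds $X_{t_\nu}$. Elsewhere they are the interior estimates in $\PP^N$. So a subsequence converges to a stable map to $\PP^N$ with image in $X_0$.

By Lemma \ref{lem:lift}, each disc component lifts to $Y$, and so does each sphere component that meets $U$. We apply the proof of Proposition \ref{prop:compact} to the lifted discs $u_\alpha$. Equation \eqref{eq:local} holds, with $V_q\cdot\tau$ replaced by the degree of $\tau$ in $\PP^N$. This is because the $V_q$, $q\in I_0$, are preimages of hyperplanes. So each $u_\alpha$ is a solution for $\bP$, or belongs to a moduli space defining $\A$.

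Choose a family of nowhere vanishing pluricanonical forms on the $X_t$, whose member on $X_0$ pulls back to $\Omega$. The index of $u_\nu$ is then $i_\partial(u_\nu)$. Since the boundaries converge, \eqref{eq:sum} holds as well.

As before, it follows that there is a single disc component, which avoids $E$ and carries no spheres. Thus $u_\nu$ converges smoothly to an element of one of the finite, regular moduli spaces defining $\B$.

Conversely, each element of those spaces has relatively compact image in $U$. Over a neighbourhood of that image, the manifolds $X_{t_\nu}$ converge smoothly to $X_0$, together with their divisors and data. By the implicit function theorem, for large $\nu$ there is exactly one nearby disc for $\mathbf Q_\nu$, and it has the same sign. So the counts agree for large $\nu$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:B}]
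Let $t_0>0$ be the given small value of $t$. Trivialize the family of manifolds $X_t$ with their divisors $V_{q,t}$ smoothly over $(0,t_0]$, extending the trivialization given by $\phi_t$. If $t'$ is close to $t$, then data on $X_{t'}$ with $\|\sigma\|<1/2$ may also be regarded as data on $X_t$: they are still tame, and the symplectic forms agree on the support of the Hamiltonians. This does not change their moduli spaces or their admissibility.

There are countably many triples $(k,\ell,\bL)$, labels included. Enumerate them so that each comes after those in its boundary. Call doubled data on $X_t$ \emph{$j$-close} if their first $j$ members lie within $1/j$ of $\bP_t$ in $C^j$, after suitable extension of the almost complex structures to $\PP^N$. For $t$ in the compact interval $[t_0/(j+1),t_0/j]$, the $X_t$ form a smooth family of compact submanifolds. So all data in some uniform $C^\infty$-neighbourhood of $\bP_t$ are $j$-close.

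In the inductive construction, we may obtain each of the first $j$ members as follows. Start with $\bP_t$. Add a continuous linear extension of the differences already prescribed on the boundary strata and thin regions. Then make an arbitrarily small perturbation, using Proposition \ref{prop:trans}. This has two consequences. First, every neighbourhood of $\bP_t$ contains admissible data with $\|\sigma\|<1/2$. Second, any two admissible choices in a sufficiently small uniform neighbourhood of $\bP_t$ are the two halves of admissible $j$-close doubled data.

Subdivide each interval $[t_0/(j+1),t_0/j]$ finely enough. We obtain a sequence $t_0>t_1>\cdots$ tending to $0$, admissible data $\bP^\nu$ on $X_{t_\nu}$, and admissible doubled data $\mathbf Q_\nu$ on $X_{t_\nu}$ with halves $\bP^\nu$ and $\bP^{\nu+1}$. We can arrange that $\mathbf Q_\nu$ is $j$-close whenever $t_\nu$ lies in the $j$th interval. Then $\mathbf Q_\nu$ converges to $\bP$.

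By Proposition \ref{prop:cont} and Lemma \ref{lem:limit}, the deformation defined by $\bP^0$ on $X_{t_0}$ is gauge equivalent to $\B$. By Lemma \ref{lem:PSt}, it is also gauge equivalent to the full subcategory of $\F(X_{t_0},A_{t_0})$ on our branes.
\end{proof}

\subsection{Transitions}\label{ss:cor}

\begin{proof}[Proof of Corollary \ref{cor:trans}]
Let $\pi:X\to X_0$ be the resolution, and $H$ an effective ample divisor on $X$. Embed the family by a high power of a relatively ample bundle, and choose a hyperplane section $A_0$ containing $\pi(H)$. By Bertini's theorem it extends to a family $A_t$ that is smooth for small $t\ne0$.

Let $D=\pi^{-1}(A_0)$. For large $k$, the divisor $k\pi^*A_0+H$ is ample with support $D$. So $X\setminus D$ is affine and contains no contracted curve. Hence $X$ and $X_0$ are both models of $M=X\setminus D$.

For each $p\in P$ and large $k$, the reflexive sheaves $\mathcal O_{X_0}(kA_0\pm D_p)$ are globally generated. So the effective divisors $kA_0\pm D_p$ have no fixed components. Together with the generators of any given $X$-cone, they generate a movable cone $\Nef$ with $A_0$ in its interior. Only finitely many $\beta\in\NE(\Nef)$ have a given value of $A_0\cdot\beta$. Now (1) follows from Theorem \ref{thm:A}, and (2) from Theorem \ref{thm:B}.
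\end{proof}

\begin{thebibliography}{GHHPS}

\bibitem[AFOOO]{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem[BK]{BK} V.~Batyrev and M.~Kreuzer, \emph{Constructing new Calabi--Yau 3-folds and their mirrors via conifold transitions}, Adv. Theor. Math. Phys. \textbf{14} (2010).

\bibitem[BCR]{BCR} A.~Brini, R.~Cavalieri and D.~Ross, \emph{Crepant resolutions and open strings}, J. Reine Angew. Math. \textbf{755} (2019).

\bibitem[CM]{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. \textbf{5} (2007).

\bibitem[FOOO]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, Amer. Math. Soc. and International Press, 2009.

\bibitem[GHHPS]{GHHPS} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and N.~Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, preprint, 2024.

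\bibitem[HS]{HS} H.~Hofer and D.~Salamon, \emph{Floer homology and Novikov rings}, in The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[LLW]{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Flops, motives, and invariance of quantum rings}, Ann. of Math. \textbf{172} (2010).

\bibitem[LR]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. \textbf{145} (2001).

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, Amer. Math. Soc., 2004.

\bibitem[McL]{McL} M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020).

\bibitem[Mor1]{Mor1} D.~Morrison, \emph{Beyond the K\"ahler cone}, in Proceedings of the Hirzebruch 65 Conference on Algebraic Geometry, Bar-Ilan Univ., 1996.

\bibitem[Mor2]{Mor2} D.~Morrison, \emph{Through the looking glass}, in Mirror symmetry III, Amer. Math. Soc., 1999.

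\bibitem[PS]{PS} T.~Perutz and N.~Sheridan, \emph{Constructing the relative Fukaya category}, arXiv:2203.15482.

\bibitem[Sei02]{Sei02} P.~Seidel, \emph{Fukaya categories and deformations}, Proceedings of the ICM (Beijing, 2002), Vol.~II.

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.

\bibitem[She]{She} N.~Sheridan, \emph{Versality of the relative Fukaya category}, Geom. Topol. \textbf{24} (2020).

\bibitem[VWX]{VWX} S.~Venugopalan, C.~Woodward and G.~Xu, \emph{Fukaya categories of blowups}, preprint, 2020.

\end{thebibliography}

\end{document}
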